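# Optimality of the Ball for the Buckling Load of a Clamped Plate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the critical buckling load of a clamped plate depends on its shape. Pólya and Szegő conjectured that the disc has the lowest load among plates of given area. We prove this for arbitrary open sets, together with its three-dimensional analogue. It is a corollary of a stronger inequality: the ratio of the buckling load to the first Dirichlet eigenvalue is smallest for the ball. We also obtain the equality cases, a stability estimate, and the Faber–Krahn inequality for the planar Stokes operator. The proof adapts the method of potential and cost functions that Correggi and Rougerie developed for surface superconductivity.

**Contents.** 1 Introduction · 2 Main Results · 3 Radial Problems and Auxiliary Functions · 4 Energy Lower Bound · 5 Rigidity and Isoperimetric Estimates · A Useful Facts on Radial Eigenfunctions

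## 1 Introduction

A thin elastic plate, clamped along its edge and compressed uniformly in its own plane, stays flat until the load reaches a critical value. In suitable units this *buckling load* is
$$
\Lambda(\Omega):=\inf_{0\neq u\in C_c^\infty(\Omega)}\frac{\int|\Delta u|^2}{\int|\nabla u|^2},\tag{1.1}
$$
where $\Omega$ is the shape of the plate and the real function $u$ is its deflection. The definition makes sense for any open set $\Omega\subset\mathbb R^d$. If $|\Omega|<\infty$, it gives the lowest eigenvalue of $\Delta^2u+\Lambda\Delta u=0$ in $H_0^2(\Omega)$.

The second order counterpart of (1.1) is the first Dirichlet eigenvalue
$$
\lambda(\Omega):=\inf_{0\neq \psi\in H_0^1(\Omega)}\frac{\int|\nabla \psi|^2}{\int \psi^2}.\tag{1.2}
$$
The Faber–Krahn inequality states that $\lambda(\Omega)\ge\lambda(\Omega^*)$, where $\Omega^*$ is a ball with the same measure as $\Omega$. Pólya and Szegő [PS] conjectured that, in the plane,
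$$
\Lambda(\Omega)\ge\Lambda(\Omega^*).\tag{1.3}
$$
See [He, Chapter 11] for the history of the problem. The main obstacle is that a minimizer of (1.1) may change sign, so that symmetrization cannot be applied directly. The closest results known to us are the following.

- Szegő [Sz] proved (1.3) under the assumption that the first eigenfunction has one sign.
- Payne's inequality $\Lambda\ge\lambda_2$ [Pa], with $\lambda_2$ the second Dirichlet eigenvalue, leads to $\Lambda(\Omega)\ge c_d\Lambda(\Omega^*)$ with $c_2\approx0.788$ and $c_3\approx0.776$ [BP, AL].
- Weinberger and Willms showed that a smooth, simply connected optimal planar domain must be a disc; see [He], and [SW] for higher dimensions.
- Optimal sets exist [AsBu, St], and their free boundary is studied in [LN]. These results do not provide the smoothness and topology required by the previous argument.
- For simply connected planar sets, $\Lambda$ is also the first eigenvalue of the Stokes operator. The disc is a local minimizer of the latter [HMP].

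Rayleigh's conjecture on the fundamental tone of a clamped plate meets the same obstacle. It was proved for $d=2,3$ in [Na, AB2] by symmetrizing the positive and negative parts separately. For buckling, that approach gives only the constants $c_d$ above [AL].

In this paper we prove (1.3) for $d=2,3$, with no assumption on the set or on the eigenfunction. We deduce it from
$$
\boxed{\ \frac{\Lambda(\Omega)}{\lambda(\Omega)}\ge\frac{\Lambda(\mathbb B)}{\lambda(\mathbb B)}\ }\tag{1.4}
$$
where $\mathbb B$ is the unit ball. To each deflection $u$ we associate a trial state $\psi$ for (1.2), which depends pointwise on $|u|$ and $|\nabla u|$. We then show that the plate energy of $u$ controls the membrane energy of $\psi$.

The method comes from a different subject. To show that the surface superconducting layer is described by a one-dimensional profile, Correggi and Rougerie [CR1, CR2] factor that profile out of the order parameter, following [LM]. One term of the remaining energy has no sign. They integrate it by parts against a *potential function*, which produces a Jacobian. They then absorb the Jacobian in the kinetic energy by proving that a *cost function* of one variable is positive. The scheme asks nothing of the zeros of the competitor, and we apply it with $\nabla u$ in the role of the order parameter.

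Two further ideas are borrowed. Certifying a family of extremals by a null Lagrangian is the classical field theory of Weierstrass and Hilbert [GH]. Transferring minimality between two problems through the quotient of their radial profiles was used for Ginzburg–Landau vortices in [CLWY]. In our setting the radial variable is not the distance to a fixed center, and is read instead from the ratio $|u|/|\nabla u|$.

**Notation.** Throughout, $d\in\{2,3\}$ and $n:=d-1$. We write $j_\nu$ for the first positive zero of the Bessel function $J_\nu$, and set
$$
\lambda_\star:=j_{d/2-1}^2=\lambda(\mathbb B),\qquad \Lambda_\star:=j_{d/2}^2=\Lambda(\mathbb B).
$$
Functions of $r\in[0,1]$ are also regarded as functions of $\xi:=1-r^2$. A prime denotes $d/dr$ and a dot denotes $d/d\xi$.

## 2 Main Results

### 2.1 Statements

**Theorem 2.1 (Buckling load and Dirichlet eigenvalue).** *Let $d\in\{2,3\}$. For every nonempty open set $\Omega\subset\mathbb R^d$,*
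$$
\Lambda(\Omega)\ge\frac{j_{d/2}^2}{j_{d/2-1}^2}\,\lambda(\Omega).\tag{2.1}
$$
*If $|\Omega|<\infty$, equality holds if and only if some connected component of $\Omega$ is a ball with first Dirichlet eigenvalue $\lambda(\Omega)$.*

*Remark 2.1 (Payne's inequality).* Ashbaugh and Benguria [AB1] proved that $\lambda_2/\lambda\le\Lambda_\star/\lambda_\star$ for bounded domains. Hence (2.1) strengthens the inequality $\Lambda\ge\lambda_2$. ∎

For the next statement, recall that the Fraenkel asymmetry $\mathcal A(\Omega)$ is the infimum of $|\Omega\,\triangle\,B|/|\Omega|$ over all balls $B$ with $|B|=|\Omega|$.

**Theorem 2.2 (The Pólya–Szegő conjecture and its stability).** *Let $d\in\{2,3\}$. There is $\gamma_d>0$ such that every nonempty open set $\Omega\subset\mathbb R^d$ of finite measure satisfies*
$$
\Lambda(\Omega)\ge\big(1+\gamma_d\,\mathcal A(\Omega)^2\big)\,\Lambda(\Omega^*).\tag{2.2}
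$$
*Moreover, $\Lambda(\Omega)=\Lambda(\Omega^*)$ if and only if $\Omega$ is a ball.*

We finally consider the first Stokes eigenvalue of a planar set,
$$
\lambda^{\rm St}(\Omega):=\inf\left\{\frac{\int|\nabla\mathbf v|^2}{\int|\mathbf v|^2}\ :\ 0\ne\mathbf v\in C_c^\infty(\Omega;\mathbb R^2),\ \operatorname{div}\mathbf v=0\right\}.
$$
When $\Omega$ has holes it can be smaller than $\Lambda(\Omega)$, because the stream function need not vanish on them. The following result answers the planar case of the question studied in [HMP].

**Theorem 2.3 (Faber–Krahn inequality for the Stokes operator).** *Every nonempty open set $\Omega\subset\mathbb R^2$ of finite measure satisfies $\lambda^{\rm St}(\Omega)\ge\pi j_1^2/|\Omega|$. Equality holds for discs.*

*Remark 2.2 (Higher dimensions).* We make no claim for $d\ge4$. The algebraic identities below hold in every dimension, but the estimates leading to Proposition 3.1 use $d\le3$. ∎

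### 2.2 Sketch of proof

Let $U$ and $f$ be the radial ground states of (1.1) and (1.2) in $\mathbb B$, and let $P=-U'$. We normalize them so that $P'(1)=f'(1)$.

**Energy decoupling.** The ratio $U/P$ is monotone. At a point where $u\neq0$ and $\nabla u\ne0$, we can therefore define an amplitude $t>0$ and a local radius $r\in(0,1)$ by
$$
|u|=t\,U(r),\qquad|\nabla u|=t\,P(r).\tag{2.3}
$$
The trial state is $\psi:=t\,f(r)$. Our goal is the inequality
$$
\int\big\{|D^2u|^2-\Lambda_\star|\nabla u|^2\big\}\ge\int\big\{|\nabla\psi|^2-\lambda_\star\psi^2\big\},\tag{2.4}
$$
from which (2.1) follows by scaling. Both sides vanish for the translates and multiples of $U$, extended by zero. We expand the difference of the integrands around the member of this family that matches $u$ and $\nabla u$ at the given point.

**The potential function.** The expansion contains terms without a sign, which are linear in $D^2u$. One of them involves the mean curvature of the level sets of $u$. We integrate these terms by parts using a potential function $F(r)$, and this produces the $2\times2$ minors of $D^2u$. The normalization $P'(1)=f'(1)$ makes $F$ vanish to the required order at both ends of $[0,1]$. As a result no contribution arises from the critical points of $u$ or from its nodal set.

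**The cost function.** What remains is a quadratic form in the deviation of $D^2u$ from its radial value. Its sign is governed by a single function $K(r)$, which does not depend on $\Omega$ or $u$. We prove $K>0$ using the product formula for Bessel functions.

Section 3 contains the one-dimensional analysis. We prove (2.4) in Section 4 and deduce the theorems in Section 5. Appendix A recalls what we need about Bessel functions.

## 3 Radial Problems and Auxiliary Functions

### 3.1 The radial profiles

With $\varphi_k$ as in Lemma A.1, set
$$
f:=\varphi_d,\qquad Q:=\varphi_{d+2},\qquad P:=rQ,\qquad U(r):=\int_r^1P(s)\,ds=\frac12\int_0^\xi Q\,d\xi .
$$
These functions are positive for $0<r<1$. They satisfy
$$
f''+\frac nrf'+\lambda_\star f=0,\qquad P''+\frac nrP'+\Big(\Lambda_\star-\frac n{r^2}\Big)P=0,\tag{3.1}
$$
with $f(1)=P(1)=0$ and $f'(1)=P'(1)=-2$. By Lemma A.1 we may write
$$
f=\xi\prod_{i\ge1}(1+A_i\xi),\qquad Q=\xi\prod_{i\ge1}(1+B_i\xi),
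$$
with $A_i,B_i>0$. We introduce
$$
\alpha:=\sum_i\frac{A_i}{1+A_i\xi}=\frac{\dot f}f-\frac1\xi,\qquad \beta:=\sum_i\frac{B_i}{1+B_i\xi}=\frac{\dot Q}Q-\frac1\xi .
$$
Both are positive and decreasing in $\xi$, the function $\xi\beta$ is increasing, and
$$
\alpha\le\frac d4,\qquad\beta\le\frac{d+2}4 .\tag{3.2}
$$
We compare the two profiles through
$$
\Theta:=\frac{f^2}{Q^2},\qquad\omega:=-\frac{\dot\Theta}{\Theta}=2(\beta-\alpha),\qquad\eta:=\Theta-r^2=\frac{f^2-P^2}{Q^2}.
$$

**Lemma 3.1 (Comparison of the profiles).** *For $0\le\xi\le1$,*
$$
1-\tfrac25\xi\le\omega\le1,\qquad\Theta\,(2+\xi\omega)^2\le e^{-\xi}(2+\xi)^2 .\tag{3.3}
$$
*Moreover $\eta=\dot\eta=0$ at $\xi=0$, the function $\ddot\eta$ is decreasing in $\xi$ with $0<\ddot\eta\le\frac75$, and*
$$
\tfrac12\xi^2-\tfrac16\xi^3\le\eta\le\tfrac7{10}\xi^2-\tfrac15\xi^3 .\tag{3.4}
$$

*Proof.* **Step 1. An integral representation.** By (A.2), $\Lambda_\star-n/r^2>\lambda_\star$ for $r\ge1$. Sturm's comparison theorem applied to (3.1) shows that the $i$-th zero of $P$ beyond $r=1$ precedes that of $f$. This means $A_i<B_i$. By (A.1) and (A.2) we also have $\sum B_i^2<1$, so $B_i<1$.

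Let $d\mu:=2\sum_i\mathbf 1_{[A_i,B_i]}(\tau)\,d\tau$. By (A.1) and (A.2), $\mu$ is a probability measure on $[0,1]$ and
$$
\int\tau\,d\mu=\sum_i(B_i^2-A_i^2)=\frac{\Lambda_\star-\lambda_\star-d-5}{12}\le\frac15 .
$$
With $v:=(1+\tau\xi)^{-1}\in[\frac12,1]$, and since $\Theta=1$ at $\xi=0$,
$$
\omega=\int v^2\,d\mu,\qquad\log\Theta=-\xi\int v\,d\mu .
$$

**Step 2. The estimates.** The representation shows that $\omega$ is positive, decreasing and convex. At $\xi=0$ we have $\omega=1$ and $\dot\omega\ge-\frac25$. This gives the first bound in (3.3). For the second, $\log y\le y-1$ yields
$$
\log\frac{\Theta\,e^{\xi}(2+\xi\omega)^2}{(2+\xi)^2}\le\xi\int(1-v)\,d\mu-\frac{2\xi}{2+\xi}\int(1-v^2)\,d\mu=\frac{\xi}{2+\xi}\int(1-v)(\xi-2v)\,d\mu\le0 .
$$
The claims on the derivatives of $\eta$ follow from $\dot\eta=1-\omega\Theta$ and $\ddot\eta=\Theta(\omega^2-\dot\omega)$. The lower bound in (3.4) follows from $\Theta\ge e^{-\xi}$.

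For the upper bound let $q:=1-\xi+\frac7{10}\xi^2-\frac15\xi^3$. Then
$$
\dot q+\big(1-\tfrac25\xi\big)q=\tfrac12\xi^2-\tfrac{12}{25}\xi^3+\tfrac2{25}\xi^4\ \ge\ 0\ \ge\ \dot\Theta+\big(1-\tfrac25\xi\big)\Theta .
$$
Since $q=\Theta$ at $\xi=0$, we conclude that $\Theta\le q$. ∎

We next study the ratio that defines the local radius. Set
$$
z:=\frac UP,\qquad\ell_Q:=\frac{\xi\dot Q}Q=1+\xi\beta,\qquad\ell_U:=\frac{\xi\dot U}U,\qquad D:=\xi+2r^2(\ell_U-\ell_Q).
$$
Logarithmic differentiation gives
$$
\frac{\dot z}z=\frac D{2r^2\xi}.\tag{3.5}
$$

**Lemma 3.2 (The local radius).** *We have $\ell_U>\ell_Q$ and*
$$
2-\xi-\tfrac23r^2\xi\beta\le D\le2-\xi .\tag{3.6}
$$
*The map $\xi\mapsto z$ is a smooth increasing diffeomorphism of $[0,1)$ onto $[0,\infty)$.*

*Proof.* Let $\langle\cdot\rangle$ denote the average over $s\in[0,\xi]$ with weight $Q(s)$, where $s$ stands for the $\xi$-variable. Integrating the derivative of $sQ(s)$ gives $\ell_U=1+\langle\ell_Q\rangle$. Hence
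$$
\ell_U-\ell_Q=1-\xi\beta(\xi)+\langle s\beta(s)\rangle .
$$
This is at most $1$, because $s\beta(s)$ increases. Since $Q(s)/s$ increases, $\langle s\rangle\ge\frac23\xi$. As $\beta$ decreases, it follows that $\ell_U-\ell_Q\ge1-\frac13\xi\beta$, which is positive by (3.2).

This proves (3.6) and $D>0$. Finally, $z=\xi/4+O(\xi^2)$ near $\xi=0$, and $z\to\infty$ as $r\to0$. ∎

### 3.2 The potential function

Let $M:=PP'-ff'$. We define the *potential function* $F$ and two related quantities by
$$
F(r):=-r^{2-n}\int_r^1s^{n-2}\Big(\frac{2P(s)^2}s-M(s)\Big)ds,\qquad S:=M-\frac nrF,\qquad g:=\frac F{P^2}.\tag{3.7}
$$

**Lemma 3.3 (Properties of the potential function).** *The functions $F/r^2$ and $S/r$ are smooth functions of $r^2$ on $[0,1]$, and both are $O(\xi^3)$ as $\xi\to0$. Moreover*
$$
F'+\frac{2(n-1)}rF+S=\frac{2P^2}r,\tag{3.8}
$$
$$
S'+\frac nrF'=2P'^2-2f'^2,\tag{3.9}
$$
$$
S'+\frac nrS+\frac nrF'+\frac{n(n-1)}{r^2}F=P'^2+\frac n{r^2}P^2-\Lambda_\star P^2-f'^2+\lambda_\star f^2 .\tag{3.10}
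$$

*Proof.* Put $T_h:=h'^2-hh''$. Differentiating and using (3.1),
$$
(r^nT_f)'=-nr^{n-2}ff',\qquad(r^nT_P)'=nr^{n-2}\Big(\frac{2P^2}r-PP'\Big).
$$
Our normalization gives $T_P(1)=T_f(1)$. Therefore
$$
\frac{nF}{r^2}=T_P-T_f .\tag{3.11}
$$
The right side is even and entire in $r$, while $M$ is odd and entire. This proves the smoothness. Since $M=r\,\frac d{d\xi}(\eta Q^2)=O(\xi^3)$ and $P^2=O(\xi^2)$, the definition (3.7) gives the order of vanishing.

Identity (3.8) is the derivative of (3.7). By (3.11),
$$
M'=2P'^2-2f'^2-\frac{nF}{r^2},
$$
which is (3.9). The left side of (3.10) equals $M'+nM/r$, and (3.1) turns this into the right side. ∎

In particular $g$ is smooth in $\xi\in[0,1]$ and vanishes at $\xi=0$. In the variable $\xi$, definition (3.7) reads
$$
\frac d{d\xi}\big(r^nQ^2g\big)=-r^{n-2}Q^2R,\qquad R:=1-\frac{\dot\eta}2-\frac\eta\xi\,\ell_Q .\tag{3.12}
$$
We shall also use
$$
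\frac d{d\xi}\big(r^nQ^2\big)=r^{n-2}Q^2\,\frac N\xi,\qquad N:=2r^2\ell_Q-\frac n2\xi .\tag{3.13}
$$

**Lemma 3.4 (Bounds on the potential function).** *For $0\le\xi\le1$ we have $-\frac7{20}\xi\le g\le0$.*

*Proof.* By Lemma 3.1, $\dot\eta$ and $\eta/\xi$ are nonnegative and increasing. Hence $R$ is decreasing. The function $r^nQ^2g$ vanishes at $\xi=0$ and $\xi=1$, and by (3.12) it first decreases and then increases. So $g\le0$.

The function $r^nQ^2(g+\frac7{20}\xi)$ also vanishes at both ends. By (3.12) and (3.13), its derivative is $r^{n-2}Q^2\xi$ times
$$
\frac{\frac7{20}(N+r^2)-R}\xi=\frac1{20\xi}+\frac{\dot\eta}{2\xi}+\frac\eta{\xi^2}+\beta\Big(\frac7{10}r^2+\frac\eta\xi\Big)-\frac7{20}\Big(3+\frac n2\Big).
$$
We claim that this expression decreases in $\xi$. Indeed,
$$
\frac{\dot\eta}\xi=\int_0^1\ddot\eta(s\xi)\,ds,\qquad\frac\eta{\xi^2}=\int_0^1(1-s)\,\ddot\eta(s\xi)\,ds,\qquad\frac d{d\xi}\frac\eta\xi=\int_0^1s\,\ddot\eta(s\xi)\,ds\le\frac7{10}.
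$$
The first two quantities decrease. The last bound shows that the positive factor multiplying $\beta$ is nonincreasing, and the claim follows. Thus $r^nQ^2(g+\frac7{20}\xi)$ first increases and then decreases, so it is nonnegative. ∎

### 3.3 Positivity of the cost function

Let $\rho:=f/P$. Regarding $\rho$ and $g$ as functions of $z$, we set
$$
\sigma:=\rho-z\frac{d\rho}{dz},\qquad m:=g-\frac z2\frac{dg}{dz}.\tag{3.14}
$$
The *cost function* is
$$
K:=1-\sigma^2-n\,m^2 .
$$

**Proposition 3.1 (Positivity of the cost function).** *For $0<\xi<1$,*
$$
\sigma^2<1-\tfrac12\xi^2,\qquad|m|\le\tfrac12\xi .
$$
*Since $n\le2$, it follows that $K>0$. We also have $2+2m-\sigma^2>0$.*

*Proof.* **Step 1. The bound on $\sigma$.** From $\rho^2=\Theta/r^2$ we get $\dot\rho/\rho=(1-r^2\omega)/(2r^2)$. Together with (3.5) this gives
$$
\sigma=\rho\Big(1-\frac{\xi(1-r^2\omega)}D\Big)=\rho\,r^2\,\frac{2(\ell_U-\ell_Q)+\xi\omega}D>0 .
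$$
In the first expression we use $1-r^2\omega>0$ and $D\le2-\xi$, and obtain
$$
\sigma\le\rho\,r^2\,\frac{2+\xi\omega}{2-\xi}.
$$
By (3.3),
$$
\sigma^2\le(1-\xi)\,e^{-\xi}\Big(\frac{2+\xi}{2-\xi}\Big)^2 .
$$
The logarithm of the right side is
$$
-\sum_{k\ge2\text{ even}}\frac{\xi^k}k-\sum_{k\ge3\text{ odd}}\big(1-2^{2-k}\big)\frac{\xi^k}k<\frac12\log(1-\xi^2).
$$
Hence $\sigma^2<\sqrt{1-\xi^2}<1-\frac12\xi^2$.

**Step 2. The upper bound on $m$.** By (3.5), $m=g-r^2\xi\dot g/D$. By (3.12) and (3.13), $r^2\dot g=-R-gN/\xi$. Therefore
$$
Dm=\xi R+g\,(N+D),\qquad N+D=2r^2\ell_U+\Big(1-\frac n2\Big)\xi\ge0 .\tag{3.15}
$$
Using $\dot\eta=1-\omega(r^2+\eta)$ and $\omega=2(\beta-\alpha)$, we rewrite $R$ as
$$
2R=1+\omega r^2-\frac{2\eta}\xi(1+\alpha\xi).\tag{3.16}
$$
By (3.4), $2\eta/\xi\ge r^2\xi$. Hence $2R\le2-\xi-r^2\xi\le D$, where we used (3.6) and $\frac23\beta<1$. Since $g\le0$, (3.15) gives $m\le\frac12\xi$.

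**Step 3. The lower bound on $m$.** By (3.15) and Lemma 3.4,
$$
D\Big(1+\frac{2m}\xi\Big)\ge2R+\frac3{10}D-\frac7{10}N .
$$
We insert (3.16), the definition of $N$, and the lower bounds on $\omega$ and $D$. The right side is then at least
$$
\frac65+\frac{2+7n}{20}\,\xi-\frac{2+8\beta}5\,\xi(1-\xi)-\frac{2\eta}\xi(1+\alpha\xi).
$$
By (3.2) and (3.4), twenty times this quantity is at least
$$
24-59\xi+34\xi^2+4\xi^3=4\xi\big(\xi-\tfrac34\big)^2+\big(24-\tfrac{245}4\xi+40\xi^2\big)\qquad\text{if }d=2,
$$
$$
24-60\xi+35\xi^2+6\xi^3=6\xi\big(\xi-\tfrac34\big)^2+\big(24-\tfrac{507}8\xi+44\xi^2\big)\qquad\text{if }d=3 .
$$
Both quadratics have negative discriminant, since $(245/4)^2<3840$ and $(507/8)^2<4224$. So $m\ge-\frac12\xi$.

Finally, $2+2m-\sigma^2>1-\xi>0$. ∎

## 4 Energy Lower Bound

Let $u\in C_c^\infty(\mathbb R^d)$, and set
$$
w:=|u|,\qquad p:=|\nabla u|,\qquad E:=\{p>0\}.
$$
The set $E\cap\{u=0\}$ is a smooth hypersurface and has measure zero. On the rest of $E$, Lemma 3.2 shows that (2.3) defines smooth functions $t$ and $r$. There we put
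$$
\mathbf e:=-\frac{\nabla w}p,\qquad H:=-D^2w .
$$
We split $H$ into the scalar $a:=\mathbf e\cdot H\mathbf e$, the vector $\mathbf b:=H\mathbf e-a\mathbf e$, and the $n\times n$ block $C$ acting on $\mathbf e^\perp$. We write $c:=\operatorname{tr}C$, and denote by $C^\circ$ the traceless part of $C$. The deviations of $a$ and $c$ from their radial values are
$$
\tilde a:=a-tP'(r),\qquad\tilde c:=c-\frac{n\,tP(r)}r .
$$
The reduced energy density is
$$
\mathcal Q[u]:=K\tilde a^2+\frac1n(\tilde c-nm\tilde a)^2-\frac{n-1}n\,g\,\tilde c^2+(2+2m-\sigma^2)|\mathbf b|^2+(1+g)|C^\circ|^2,\tag{4.1}
$$
with coefficients evaluated at $r$. By Lemma 3.4 and Proposition 3.1, $\mathcal Q[u]\ge0$. It vanishes only where $\tilde a$, $\tilde c$, $\mathbf b$ and $C^\circ$ all vanish.

**Proposition 4.1 (Energy decoupling).** *The function $\psi=tf(r)$ extends to a nonnegative Lipschitz function on $\mathbb R^d$ with $\operatorname{supp}\psi\subset\operatorname{supp}u$ and $\nabla\psi=0$ a.e. outside $E$. It satisfies*
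$$
\int_{\mathbb R^d}\big\{|\Delta u|^2-\Lambda_\star|\nabla u|^2\big\}=\int_E\big\{|\nabla\psi|^2-\lambda_\star\psi^2\big\}+\int_E\mathcal Q[u].\tag{4.2}
$$

### 4.1 Preliminary constructions

We regard $t$ and $r$ as functions of $(w,p)\in(0,\infty)^2$ and define
$$
\hat f:=tf(r)=p\rho,\qquad\hat S:=t^2S(r),\qquad\hat F:=t^2F(r)=p^2g .
$$
Since $z=w/p$, definition (3.14) says that
$$
\hat f_p=\sigma,\qquad\hat F_p=2pm .\tag{4.3}
$$
For any function of the form $\hat h=t^kh(r)$, differentiation in $t$ and $r$ at $t=1$ gives
$$
U\hat h_w+P\hat h_p=kh,\qquad-P\hat h_w+P'\hat h_p=h' .\tag{4.4}
$$
Consequently, at $t=1$,
$$
\hat h_p=\frac{Uh'+kPh}{P^2+UP'},\tag{4.5}
$$
where the denominator equals $-P^2z'$ and is positive. We shall integrate by parts using the vector field
$$
X:=\hat S\,\mathbf e+g\,\big(\Delta u\,\nabla u-D^2u\,\nabla u\big).\tag{4.6}
$$

**Lemma 4.1 (Critical points and nodal set).** *Both $\psi$ and $X$ extend to Lipschitz maps on $\mathbb R^d$, supported in $\operatorname{supp}u$. Outside $E$ we have $X=0$ and $\psi=|u|f(0)/U(0)$.*

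*Proof.* For $(s,\mathbf q)\in\mathbb R\times\mathbb R^d$, put $w=|s|$ and $p=|\mathbf q|$. It suffices to show that the three maps
$$
\hat f,\qquad\operatorname{sgn}(s)\,\hat S\,\mathbf q/p,\qquad g\,\mathbf q
$$
extend to locally Lipschitz functions of $(s,\mathbf q)$. They are positively homogeneous of degrees $1$, $2$ and $1$, so we may work away from the origin. They are smooth where $s\ne0$ and $\mathbf q\neq0$.

Near a point with $\mathbf q=0$ and $s\ne0$, the relation $p^2/w^2=r^2Q^2/U^2$ makes $r^2$ a smooth function of $p^2/w^2$. We have $\hat f=w\,f/U$ and $\hat S/p=w\,S/(PU)$. By Lemma 3.3, the functions $f/U$, $S/(PU)$ and $g$ are smooth in $r^2$ near $r=0$. So all three maps are smooth there, and the last two vanish at $\mathbf q=0$.

Near a point with $s=0$ and $\mathbf q\ne0$, Lemma 3.2 makes $\xi$ a smooth function of $w/p$. We have $\hat f=p\rho$ and $\hat S=p^2S/P^2$, and the functions $\rho$, $S/P^2$ and $g$ are smooth in $\xi$ near $\xi=0$. By Lemma 3.3, $S/P^2$ vanishes at $\xi=0$. Hence the factor $\operatorname{sgn}(s)$ creates no jump, and all three maps are locally Lipschitz. ∎

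### 4.2 The pointwise identity

**Lemma 4.2 (Reduction to the cost function).** *Where $u\ne0$ and $\nabla u\ne0$,*
$$
|D^2u|^2-\Lambda_\star|\nabla u|^2-|\nabla\psi|^2+\lambda_\star\psi^2-\operatorname{div}X=\mathcal Q[u].\tag{4.7}
$$

*Proof.* Both sides are homogeneous of degree two in $u$ and invariant under $u\mapsto-u$. We may thus assume that $u>0$ and $t=1$ at the point considered.

**Step 1. The divergence.** We have
$$
\nabla w=-p\mathbf e,\qquad\nabla p=a\mathbf e+\mathbf b,\qquad\operatorname{div}\mathbf e=c/p .
$$
The field $Y:=\Delta u\,\nabla u-D^2u\,\nabla u$ equals $p(c\,\mathbf e-\mathbf b)$, and
$$
\operatorname{div}Y=(\Delta u)^2-|D^2u|^2=2(ac-|\mathbf b|^2)+c^2-|C|^2 .
$$
Using $g=\hat F/p^2$ and (4.3), we obtain
$$
\operatorname{div}X=-p\hat S_w+a\hat S_p+\Big(\frac{\hat S}p-\hat F_w\Big)c+2m\big(ac-|\mathbf b|^2\big)+g\big(c^2-|C|^2\big).
$$
We also have
$$
|\nabla\psi|^2=(\sigma a-p\hat f_w)^2+\sigma^2|\mathbf b|^2,\qquad|D^2u|^2=a^2+2|\mathbf b|^2+|C|^2,\qquad|C|^2=\frac{c^2}n+|C^\circ|^2 .
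$$
The left side of (4.7) is therefore
$$
\Pi(a,c)+(2+2m-\sigma^2)|\mathbf b|^2+(1+g)|C^\circ|^2,
$$
where
$$
\begin{aligned}
\Pi(a,c):={}&a^2-(\sigma a-P\hat f_w)^2-2m\,ac+\frac{1-(n-1)g}n\,c^2\\
&-a\hat S_p-\Big(\frac SP-\hat F_w\Big)c+P\hat S_w-\Lambda_\star P^2+\lambda_\star f^2 .
\end{aligned}
$$

**Step 2. Expansion at the radial values.** We show that $\Pi$ and its gradient vanish at $(a,c)=(P',nP/r)$. By (4.3) and (4.4),
$$
\sigma P'-P\hat f_w=f',\qquad P'\hat S_p-P\hat S_w=S',\qquad2mP'-\hat F_w=F'/P .
$$
With these relations, the value of $\Pi$ at that point is the right side of (3.10) minus its left side, hence zero. Next, by (3.8),
$$
\partial_c\Pi=\frac1P\Big(\frac{2P^2}r-\frac{2(n-1)}rF-S-F'\Big)=0 .
$$
Finally,
$$
\partial_a\Pi=2P'-2\sigma f'-\hat S_p-\frac nr\hat F_p .
$$
By (4.5), (3.9) and $S+nF/r=PP'-ff'$,
$$
\hat S_p+\frac nr\hat F_p=\frac{2U(P'^2-f'^2)+2P(PP'-ff')}{P^2+UP'}=2P'-2f'\,\frac{Uf'+Pf}{P^2+UP'}=2P'-2\sigma f' .
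$$
So $\partial_a\Pi=0$ as well. Since $\Pi$ is a quadratic polynomial,
$$
\Pi=(1-\sigma^2)\tilde a^2-2m\,\tilde a\tilde c+\frac{1-(n-1)g}n\,\tilde c^2 .
$$
Completing the square gives (4.1). ∎

*Proof of Proposition 4.1.* A Lipschitz map has zero gradient a.e. on its zero set. We apply this to $\nabla u$, to $X$ and to $\psi-|u|f(0)/U(0)$. By Lemma 4.1, the quantities $D^2u$, $\operatorname{div}X$ and $\nabla\psi$ then vanish a.e. outside $E$. In particular
$$
\int_E\operatorname{div}X=\int_{\mathbb R^d}\operatorname{div}X=0,\qquad\int_E|D^2u|^2=\int_{\mathbb R^d}|D^2u|^2=\int_{\mathbb R^d}|\Delta u|^2 .
$$
Integrating (4.7) over $E$ gives (4.2). ∎

## 5 Rigidity and Isoperimetric Estimates

*Proof of Theorem 2.1.* **Step 1. The inequality.** There is nothing to prove if $\lambda(\Omega)=0$. Otherwise, both sides of (2.1) scale in the same way, and we may assume $\lambda(\Omega)=\lambda_\star$. If $u\in C_c^\infty(\Omega)$, then $\psi\in H_0^1(\Omega)$, and
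$$
\int_E\big\{|\nabla\psi|^2-\lambda_\star\psi^2\big\}\ge\int_\Omega\big\{|\nabla\psi|^2-\lambda_\star\psi^2\big\}\ge0 .
$$
Proposition 4.1 now gives
$$
\int\big\{|\Delta u|^2-\Lambda_\star|\nabla u|^2\big\}\ge\int_E\mathcal Q[u]\ge0 .\tag{5.1}
$$
This proves (2.1). If a component of $\Omega$ is a unit ball, then $\Lambda(\Omega)\le\Lambda_\star$, so equality holds.

**Step 2. Local rigidity.** Conversely, assume that $|\Omega|<\infty$, $\lambda(\Omega)=\lambda_\star$ and $\Lambda(\Omega)=\Lambda_\star$. By compactness of the embedding $H_0^2(\Omega)\subset H_0^1(\Omega)$, there is a minimizer $u\in H_0^2(\Omega)$. It solves $\Delta^2u+\Lambda_\star\Delta u=0$, so it is real analytic in $\Omega$. Since $d\le3$, its extension by zero is continuous on $\mathbb R^d$. Changing its sign if necessary, we may assume that the open set
$$
O:=\{\mathbf x\in\Omega:u>0,\ \nabla u\ne0\}
$$
is nonempty.

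Take $u_k\in C_c^\infty(\Omega)$ converging to $u$ in $H^2$, with a.e. convergence of all derivatives up to order two. The density $\mathcal Q$ depends continuously on $(u,\nabla u,D^2u)$ where $u\neq0$ and $\nabla u\ne0$. By (5.1) and Fatou's lemma, $\mathcal Q[u]=0$ in $O$. Thus
$$
a=tP'(r),\qquad\mathbf b=0,\qquad C=\frac pr\,I\qquad\text{in }O .
$$
It follows that $\nabla w=tU'(r)\,\mathbf e$ and $\nabla p=tP'(r)\,\mathbf e$. The map $(t,r)\mapsto(w,p)$ is a diffeomorphism, so $\nabla t=0$ and $\nabla r=\mathbf e$. Moreover $\nabla\mathbf e=(I-\mathbf e\otimes\mathbf e)/r$, and hence $\nabla(r\mathbf e)=I$. On a small ball in $O$ we therefore have
$$
u(\mathbf x)=t\,U(|\mathbf x-\mathbf x_0|),\tag{5.2}
$$
with $t>0$ and $\mathbf x_0$ constant.

**Step 3. Conclusion.** The profile $U$ is an even entire function. By analyticity, (5.2) holds on a whole component $\Omega_0$ of $\Omega$.

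We check that $U$ vanishes on $[0,\infty)$ only at $r=1$. Put $J:=P'+nP/r$. By (3.1), $J'=-\Lambda_\star P$, so that
$$
\Lambda_\star U=J+2,\qquad(J^2+\Lambda_\star P^2)'=-2n\Lambda_\star P^2/r .
$$
Since $J^2+\Lambda_\star P^2=4$ at $r=1$, we get $|J|<2$ for $r>1$. So $U>0$ there, as it is for $r<1$.

As $u=0$ on $\partial\Omega_0$, this boundary lies in the unit sphere centered at $\mathbf x_0$. Because $\Omega_0$ has finite measure, it is the corresponding unit ball. ∎

*Proof of Theorem 2.2.* Brasco, De Philippis and Velichkov [BDV] proved that there is $\gamma_d>0$ such that
$$
\lambda(\Omega)\ge\big(1+\gamma_d\,\mathcal A(\Omega)^2\big)\lambda(\Omega^*)
$$
for every open set of finite measure. Multiplying by $\Lambda_\star/\lambda_\star$ and using (2.1) gives (2.2).

If $\Lambda(\Omega)=\Lambda(\Omega^*)$, then equality holds in (2.1) and $\lambda(\Omega)=\lambda(\Omega^*)$. By Theorem 2.1, one component of $\Omega$ is a ball with the same radius as $\Omega^*$. It has full measure in $\Omega$, so there is no other component. ∎

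For the Stokes operator we need a form of the Faber–Krahn inequality that does not count the regions where the trial state is flat. We prove it by Bossel's method [Bo].

**Lemma 5.1 (Faber–Krahn inequality with flat regions).** *Let $\psi\ge0$ be Lipschitz and compactly supported. Assume that $\nabla\psi=0$ a.e. outside a measurable set $E$ with $|E|<|\mathbb B|$. Then $\int_E|\nabla\psi|^2\ge\lambda_\star\int_E\psi^2$.*

*Proof.* The function $\phi:=-f'/f=2r(\xi^{-1}+\alpha)$ is nonnegative and increasing in $r\in[0,1)$. By (3.1) it satisfies
$$
\phi'+\frac nr\phi=\phi^2+\lambda_\star .
$$
Let $\psi^*$ be the radially nonincreasing rearrangement of $\psi\mathbf 1_E$. Let $\varrho(s)$ be the radius of the ball $\{\psi^*>s\}$, which stays bounded away from $1$. Put $\chi:=\phi(\varrho(\psi))$.

The coarea formula, the isoperimetric inequality and the divergence theorem give
$$
\int_E2\chi\psi|\nabla\psi|=\int_0^\infty2s\,\phi(\varrho(s))\operatorname{Per}\{\psi>s\}\,ds\ge\int_0^\infty2s\,\phi(\varrho(s))\,|\partial\mathbb B|\,\varrho(s)^n\,ds=\int\big(\phi(|\mathbf y|)^2+\lambda_\star\big)\psi^{*2}\,d\mathbf y .
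$$
Since $\varrho(\psi^*(\mathbf y))\le|\mathbf y|$, equimeasurability gives
$$
\int_E\chi^2\psi^2\le\int\phi(|\mathbf y|)^2\psi^{*2}\,d\mathbf y .
$$
We conclude by integrating $|\nabla\psi|^2\ge2\chi\psi|\nabla\psi|-\chi^2\psi^2$ over $E$. ∎

*Proof of Theorem 2.3.* By scaling, assume $|\Omega|=\pi$. A divergence-free field $\mathbf v\in C_c^\infty(\Omega;\mathbb R^2)$ can be written as $\nabla^\perp u$ with $u\in C_c^\infty(\mathbb R^2)$. The set $E=\{\mathbf v\ne0\}$ is compactly contained in $\Omega$, so $|E|<\pi$. Proposition 4.1 and Lemma 5.1 give
$$
\int|\nabla\mathbf v|^2=\int|\Delta u|^2\ge\Lambda_\star\int|\nabla u|^2=j_1^2\int|\mathbf v|^2 .
$$
For the unit disc, the reverse bound follows from $\lambda^{\rm St}(\mathbb B)\le\Lambda(\mathbb B)=j_1^2$. ∎

## A Useful Facts on Radial Eigenfunctions

For $k\ge2$ and $\nu=k/2-1$, let $\varphi_k$ be the multiple of $r^{-\nu}J_\nu(j_\nu r)$ with $\varphi_k'(1)=-2$. It is even and entire, and it solves
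$$
\varphi_k''+\frac{k-1}r\varphi_k'+j_\nu^2\varphi_k=0 .
$$

**Lemma A.1 (Product formula and sum rules).** *Let $r_1<r_2<\dots$ be the zeros of $\varphi_k$ in $(1,\infty)$, and let $\tau_i:=(r_i^2-1)^{-1}$. Then*
$$
\varphi_k=\xi\prod_{i\ge1}(1+\tau_i\xi),\qquad\sum_i\tau_i=\frac k4,\qquad\sum_i\tau_i^2=\frac{4j_\nu^2-k^2-8k}{48}.\tag{A.1}
$$

*Proof.* The classical product formula [Wa, §15.41] states that $\varphi_k$ is a multiple of $(1-r^2)\prod_i(1-r^2/r_i^2)$. Substituting $r^2=1-\xi$ and using the normalization gives the first identity.

In the variable $\xi$, the differential equation reads $4(1-\xi)\ddot\varphi_k-2k\dot\varphi_k+j_\nu^2\varphi_k=0$. Hence
$$
\varphi_k=\xi+\frac k4\xi^2+\frac{k^2+2k-j_\nu^2}{24}\xi^3+O(\xi^4).
$$
Comparing coefficients with the product gives the two sums. ∎

The only numerical input of the paper is the tabulated values
$$
j_0=2.4048\ldots,\qquad j_1=3.8317\ldots,\qquad j_{1/2}=\pi,\qquad j_{3/2}=4.4934\ldots
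$$
They give $\Lambda_\star-\lambda_\star=8.89\ldots$ for $d=2$ and $\Lambda_\star-\lambda_\star=10.32\ldots$ for $d=3$. In both cases
$$
n<\Lambda_\star-\lambda_\star<d+\frac{37}5,\qquad\Lambda_\star<21 .\tag{A.2}
$$
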